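# Rakhmanov's theorem on rectifiable curves, arcs and planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rakhmanov's theorem says that orthogonal polynomials on a circle or an interval have ratio asymptotics whenever the density of the measure is positive almost everywhere. We prove this for every rectifiable Jordan curve or arc, and more generally for the outer boundary of any continuum, provided that boundary has finite length. We also prove it for measures with almost everywhere positive area density on an arbitrary bounded domain. No Szegő condition is assumed. The measure may have an arbitrary singular part, arbitrary interior mass, and infinitely many exterior mass points accumulating at the boundary.

## 1. Introduction

Let $\mu$ be a finite positive measure with compact infinite support in $\mathbb C$, and let $p_n(z)=\kappa_nz^n+\cdots$, $\kappa_n>0$, be its orthonormal polynomials.

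Let $K$ be a compact connected set with more than one point such that $\Omega=\hat{\mathbb C}\setminus K$ is connected. Let
$$\Psi(w)=b_{-1}w+b_0+b_1w^{-1}+\cdots,\qquad b:=b_{-1}=\operatorname{cap}K,$$
map $\Delta=\{|w|>1\}\cup\{\infty\}$ conformally onto $\Omega$, and put $\Phi=\Psi^{-1}$. Write $m$ for normalized Lebesgue measure on the unit circle $\mathbb T$. Then $\omega=\Psi_*m$ is the equilibrium measure of $K$.

The problem is whether almost everywhere positivity of the density of $\mu$ forces $p_{n+1}/p_n\to\Phi$.

### Previous results

*On a line or a circle* the answer is known. Rakhmanov [17] proved it for the interval and the circle. Máté, Nevai and Totik [13] added $L^1$ convergence of $|p_n|^2\mu'$ on the circle. Bello Hernández and López Lagomasino [3] treated circular arcs. Denisov [8] allowed infinitely many real mass points outside an interval. Remling [19] explained these results by showing that right limits are reflectionless; see [4] for the circle. These proofs use recurrences and positivity properties special to the line and the circle.

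*On other sets*, ratio asymptotics have been obtained under quantitative lower bounds on the measure.

- They follow from strong asymptotics under Szegő's condition $\int\log(d\mu/d\omega)\,d\omega>-\infty$. See Widom [24] for smooth curves and arcs, and Nazarov, Volberg and Yuditskii [14] for the disk with additional mass. Buchecker, Eichinger and Zinchenko [5] treat Szegő-class measures on $C^{1+\alpha}$ Jordan regions.
- For area measures, strong asymptotics are known under regularity assumptions on the boundary and the weight; see [2], [11] and their references.
- Simanek [22] treated lemniscates, assuming bounded point evaluations.

Saff [20] conjectured that $p_n/(zp_{n-1})\to1$ for a class of measures on the closed disk (I rely on the account in [21, §3.1]). Simanek [21] proved this limit for regular measures along a subsequence of density one. I know of no earlier proof of Rakhmanov's theorem for a Jordan curve or arc that is not contained in a line or a circle.

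### The result

Throughout, $Z=\operatorname{supp}\mu\setminus K$ is assumed to have no accumulation point in $\Omega$. We consider two hypotheses.

**(A)** $\partial K$ has finite one-dimensional Hausdorff measure, and $\omega\ll\mu$.

**(B)** There is a connected open set $O\subset K$ with $\partial K\subset\overline O$ on which the density of $\mu$ with respect to area is positive almost everywhere.

In particular, (A) holds if $\partial K$ is any rectifiable Jordan curve or arc and $d\mu/ds>0$ almost everywhere on it. In (B), $O$ can be any bounded domain, with $K$ the polynomial hull of $\overline O$.

**Theorem 1.** *Assume (A) or (B). Then, as $n\to\infty$:*

1. *$\kappa_n/\kappa_{n+1}\to\operatorname{cap}K$, and $p_{n+1}/p_n\to\Phi$ locally uniformly in $\mathbb C\setminus(K\cup Z)$.*
2. *Every compact subset of $\mathbb C\setminus(K\cup Z)$ is eventually free of zeros of $p_n$. Each point of $Z$ attracts exactly one zero.*
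3. *$p_{n+j}\overline{p_n}\,\mu\to\Psi_*(w^jm)$ weakly for every $j\in\mathbb Z$. In particular $|p_n|^2\mu\to\omega$.*
4. *$\big\|zp_n-\sum_{j=-1}^nb_jp_{n-j}\big\|_{L^2(\mu)}\to0$.*
5. *If (A) holds, $\partial K$ is a Jordan curve and $Z=\emptyset$, then $|p_n|^2\mu\to\omega$ in total variation.*

For $K=[-2,2]$, part 4 contains the Denisov–Rakhmanov theorem. For the closed disk, part 1 gives the limit in Saff's conjecture along the full sequence, whenever either the area density or the arc-length density is positive almost everywhere. Positivity cannot be replaced by regularity, even on the circle [21, §3.1].

### Method

The argument has a parallel in Alves [1], who builds on Charlier [7] and Groot–Kuijlaars [10]. There a $2\times2$ matrix weight is split into rank-one pieces, one for each sheet of a spectral curve of genus zero. On that curve the matrix problem becomes a scalar problem about Laurent polynomials.

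A similar structure appears in the limits of the matrix measures $(p_{n+i}\overline{p_{n+j}}\,\mu)_{i,j=0,1}$. The sheets are now the sides of $\partial K$, and the genus-zero curve is the double of $\Omega$, with coordinate $w$. The outcome is that every limit equals
$$\Psi_*\Big[\binom1w(1,\ \bar w)\,m\Big].$$
On an arc this is a sum of two rank-one pieces, as in [1].

In [1] the splitting follows from an algebraic eigenvector equation. Here it has to be proved analytically. Section 4 shows that the contribution of each sheet is positive, and Section 5 supplies the Hardy space estimate needed to continue it to the double. No theorem of [1] is used.

**Notation.** For a finite measure $\tau$, let $\|\tau\|$ be its total variation, and put
$$\mathcal C\tau(z)=\int\frac{d\tau(x)}{z-x},\qquad L_\tau(z)=\int\log|z-x|\,d\tau(x).$$
We use standard facts about the Hardy classes $H^p$ and the Smirnov classes $E^p$ from [9].

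## 2. Reduction to a Laurent polynomial identity

Put $a_n=\kappa_n/\kappa_{n+1}=\langle zp_n,p_{n+1}\rangle$, a bounded sequence, and $q_n=\mathcal C[\overline{p_n}\mu]$. For polynomials $f,h$ define the polynomial
$$W(f,h)(z)=\int\frac{f(z)-f(x)}{z-x}\,\overline{h(x)}\,d\mu(x).$$
Wherever $\int|z-x|^{-1}d\mu(x)<\infty$, we have
$$W(f,h)=f\,\mathcal C[\bar h\mu]-\mathcal C[f\bar h\mu].\tag{2.1}$$
Orthogonality gives $W(p_i,p_j)=0$ for $i\le j$, and $W(p_{n+1},p_n)=1/a_n$. The first of these classical identities is also the starting point of [20, 21].

Take any subsequence along which $a_n\to a\ge0$ and $p_{n+i}\overline{p_{n+j}}\mu\to\sigma_{ij}$ weakly for $i,j\in\{0,1\}$. By Bessel's inequality, $p_n\to0$ weakly in $L^2(\mu)$. Hence $p_n\to0$ at each point of $Z$, and the $\sigma_{ij}$ are supported in $K$.

For $\beta\in\mathbb C$ put $f_n=p_n+\beta a_np_{n+1}$. Then
$$f_n\to0\ \text{weakly in }L^2(\mu),\qquad W(f_n,f_n)\equiv\beta,\qquad |f_n|^2\mu\to\sigma\ \text{weakly},\tag{2.2}$$
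where
$$\sigma=\sigma_{00}+\beta a\sigma_{10}+\bar\beta a\sigma_{01}+|\beta|^2a^2\sigma_{11},\qquad\|\sigma\|=1+|\beta|^2a^2.$$

**Proposition 2.** *Assume (A) or (B). For every $\beta$, the function*
$$g(w)=w\Psi'(w)\big(\beta+\mathcal C\sigma(\Psi(w))\big),\qquad |w|>1,$$
*equals the Laurent polynomial $b\beta w+\|\sigma\|+b\bar\beta w^{-1}$.*

We prove this in Sections 3–6. First we deduce parts 1–4 of Theorem 1.

**Proof of part 1.** Both sides of the identity in Proposition 2 are polynomials in $\beta,\bar\beta$. Comparing constant terms and coefficients of $\bar\beta$ gives
$$\mathcal C\sigma_{00}=\Phi'/\Phi,\qquad a\,\mathcal C\sigma_{01}=b\,\Phi'/\Phi^2\qquad\text{in }\Omega.$$
Since $\int d\sigma_{01}=0$ and $\int x\,d\sigma_{01}=a$, we have $\mathcal C\sigma_{01}=az^{-2}+O(z^{-3})$. Also $\Phi'/\Phi^2=bz^{-2}+O(z^{-3})$. Thus $a^2=b^2$, so $a=b$.

These limits do not depend on the subsequence. By (2.1), along the full sequence,
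$$a_n\to b,\qquad p_nq_n\to\Phi'/\Phi,\qquad p_nq_{n+1}\to\Phi'/\Phi^2,\tag{2.3}$$
locally uniformly in $\mathbb C\setminus(K\cup Z)$. The limit functions do not vanish. Hence
$$\frac{p_{n+1}}{p_n}=\frac{p_{n+1}q_{n+1}}{p_nq_{n+1}}\to\Phi.$$

**Proof of part 2.** The first assertion follows from (2.3). Take a small circle around $\eta\in Z$. By (2.3), $p_nq_n$ has winding number zero on it for large $n$. Inside, $q_n$ has at most one simple pole, so $p_n$ has at most one zero.

By part 1, $|p_n|\to\infty$ uniformly on the circle, whereas $p_n(\eta)\to0$. By the minimum principle, $p_n$ has a zero inside for large $n$.

**Proof of parts 3 and 4.** For a polynomial $R$ and $j\in\mathbb Z$, integration over a large circle gives
$$\langle Rp_n,p_{n+j}\rangle=\frac1{2\pi i}\oint R\,p_nq_{n+j}\,dz\longrightarrow\frac1{2\pi i}\oint R\,\Phi^{-j-1}\Phi'\,dz=\int_{\mathbb T}R(\Psi(w))w^{-j}dm=:\hat R_j.$$
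Bessel's inequality yields
$$\liminf\|Rp_n\|^2\ge\sum_j|\hat R_j|^2=\int|R|^2d\omega.\tag{2.4}$$

Let $\tau$ be a weak limit point of $|p_n|^2\mu$. It is a probability measure on $K$ with $\mathcal C\tau=\Phi'/\Phi$ in $\Omega$. Thus $L_\tau=L_\omega=\log|b\Phi|$ in $\Omega$. On $K$ we have $L_\omega=\log b$, while $L_\tau\le\log b$ by the maximum principle. So $L_\omega-L_\tau$ is nonnegative with compact support. By (2.4) with $R=z$,
$$4\int(L_\omega-L_\tau)\,dA=2\pi\int|z|^2d(\omega-\tau)\le0.$$
Therefore $\tau=\omega$.

It follows that $\|Rp_n\|^2\to\sum_j|\hat R_j|^2$. Combined with the convergence of the coefficients, this gives
$$\Big\|Rp_n-\sum_{j\ge-n}\hat R_jp_{n+j}\Big\|\to0.$$
Taking $R=z$ proves part 4. For polynomials $R,Q$ we also obtain
$$\langle Rp_{n+j},Qp_n\rangle\to\int_{\mathbb T}R(\Psi)\overline{Q(\Psi)}\,w^j\,dm.$$
Part 3 follows by the Stone–Weierstrass theorem. ∎

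## 3. Proposition 2 under hypothesis (B)

If measures with a common compact support and bounded total variation converge weakly, their Cauchy transforms converge in $L^1_{\rm loc}(dA)$. To see this, split $1/z$ into a continuous function and a function of small $L^1$ norm.

Hence $\mathcal C[\overline{f_n}\mu]\to0$ in area measure on $O$. The $f_n$ are bounded in area measure on $O$, because they are bounded in $L^2(\mu)$ and the area density is positive almost everywhere. By (2.1) and (2.2),
$$\beta+\mathcal C[|f_n|^2\mu]=f_n\,\mathcal C[\overline{f_n}\mu]\to0\quad\text{in measure on }O.$$
Thus $\beta+\mathcal C\sigma=0$ almost everywhere on $O$.

The subharmonic function $h=L_\sigma+\operatorname{Re}(\beta z)$ satisfies $2\partial h=\beta+\mathcal C\sigma$. So it equals a constant $h_0$ on $O$. A connected set with more than one point is non-thin at every point of its closure [18, Theorem 3.8.3]. Hence $h=h_0$ on $\partial K$.

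We claim that $h(z)\to h_0$ as $z\in\Omega$ tends to $x\in\partial K$. Upper semicontinuity gives $\limsup h(z)\le h_0$. For the other inequality, let $z'\in\partial K$ be a point of $K$ nearest to $z$. Then $|z'-y|\le2|z-y|$ for $y\in K$. So, for fixed $r>0$,
$$h(z)-h(z')\ge-\sigma(D(x,r))\log2+o(1).$$
Since $h(x)$ is finite, $\sigma(\{x\})=0$. Letting $r\to0$ proves the claim.

Thus $h\circ\Psi-h_0$ is harmonic in $1<|w|<\infty$ and tends to zero at $\mathbb T$. At infinity it equals $\|\sigma\|\log|w|+\operatorname{Re}(b\beta w)+O(1)$. By the maximum principle,
$$h(\Psi(w))-h_0=\|\sigma\|\log|w|+b\operatorname{Re}(\beta w-\bar\beta/w).$$
Applying $2w\,\partial_w$ gives the proposition. ∎

## 4. The contribution of each sheet is positive

Let $\Gamma$ be a positively oriented $C^1$ Jordan curve, with interior $V$, unit tangent $t$ and arc length $ds$. Subscripts $+$ and $-$ denote nontangential limits from the interior and the exterior. We need three known facts.

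**(F1)** The Cauchy projection
$$P\varphi=-\frac1{2\pi i}\,\mathcal C_+[\varphi\,t\,ds]$$
is a bounded projection of $L^2(\Gamma)$ onto $E^2(V)$ [6], and $P-P^*$ is compact [12]. The orthogonal complement of $E^2(V)$ is $\{\overline{th}:h\in E^2(V)\}$.

Let $S$ be the orthogonal projection onto $E^2(V)$. Then $P-S=S(P-P^*)$ is compact. The commutator of $P$ with a rational function without poles on $\Gamma$ has finite rank. By uniform approximation, $P$ and $S$ have compact commutators with all continuous functions on $\Gamma$.

**(F2)** Let $0<r<1$. If a finite complex measure $\tau$ is carried by $\mathbb C\setminus V$, then $\mathcal C\tau\in E^r(V)$ and $\|\mathcal C_+\tau\|_{L^r(\Gamma)}\le C_r\|\tau\|$. If $\tau$ is carried by $\overline V$, the same bound holds for $\mathcal C_-\tau$. For $\varphi\in L^1(\Gamma)$,
$$\mathcal C_+[\varphi\,ds]-\mathcal C_-[\varphi\,ds]=-2\pi i\,\bar t\varphi.$$
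For measures on $\Gamma$, the bounds follow from [6] and the standard weak $(1,1)$ estimate. The general case follows by balayage onto $\Gamma$.

**(F3)** If $\chi:\mathbb D\to V$ is conformal, then $\arg\chi'$ is continuous on $\overline{\mathbb D}$ (Lindelöf). Consequently $\chi'$ and $1/\chi'$ lie in every $H^p$ with $p<\infty$, and $\chi$ preserves null sets and nontangential approach [16, Chapter 10].

In the next theorem, $\mu$ is an arbitrary finite positive measure with compact support. Call a compact set $F\subset\Gamma$ *good* if $\mu|_F=\rho\,ds|_F$ for some positive continuous function $\rho$ on $\Gamma$.

**Theorem 3.** *Let $E\subset\Gamma$ be a Borel set with $ds|_E\ll\mu$. Let $f_n$ be polynomials satisfying (2.2), with $\sigma(V)=0$. Put*
$$J=\frac{it}{2\pi}\,(\beta+\mathcal C_+\sigma).$$

*(a) We have $J\ge0$ almost everywhere on $E$, and $\int_EJ\,ds\le\sigma(E)$.*

*(b) If in addition $\mu(V)=0$ and $\sigma|_E=J\,ds|_E$, then $|f_n|^2\mu\to\sigma$ in total variation on every good set $F\subset E$.*

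**Proof.** By Lusin's theorem, good sets exhaust $E$ up to length zero. So it suffices to work on a good set $F\subset E$. We may pass to subsequences freely.

*Step 1: sweeping the mass out of $V$.* Write $\mu^{\rm in}=\mu|_V$ and $\mu^{\rm out}=\mu-\mu^{\rm in}$. The balayage of $|f_n|^2\mu^{\rm in}$ onto $\Gamma$ has the form $\lambda_n\,ds$ with $\lambda_n\ge0$. Put
$$\sigma_n=|f_n|^2\mu^{\rm out}+\lambda_n\,ds.$$
Then $\sigma_n\to\sigma$ weakly. Indeed, replace a continuous test function inside $V$ by the harmonic extension of its values on $\Gamma$, and use $\sigma(V)=0$.

Split the integral defining $W(f_n,f_n)$ according to $\mu=\mu^{\rm out}+\mu^{\rm in}$. Both parts are polynomials in $z$. Evaluate the first on $\Gamma$ from the interior and the second from the exterior, using (2.1). Outside $\overline V$, the measures $|f_n|^2\mu^{\rm in}$ and $\lambda_n\,ds$ have the same Cauchy transform. The jump formula in (F2) therefore gives, almost everywhere on $\Gamma$,
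$$\frac{it}{2\pi}(\beta+\mathcal C_+\sigma_n)=\frac{it}{2\pi}f_n\Big(\mathcal C_+[\overline{f_n}\mu^{\rm out}]+\mathcal C_-[\overline{f_n}\mu^{\rm in}]\Big)+\lambda_n.\tag{4.1}$$

*Step 2: only $\mu|_F$ matters in the bracket.* Let $N_\delta=\{x:0<\operatorname{dist}(x,F)<\delta\}$. The total variation of $\overline{f_n}\mu|_{N_\delta}$ is at most $\|f_n\|\,\mu(N_\delta)^{1/2}$. This tends to zero with $\delta$, uniformly in $n$. By (F2), the contribution of $N_\delta$ to the bracket is uniformly small in measure.

For fixed $\delta$, the contribution of $\{\operatorname{dist}(x,F)\ge\delta\}$ tends to zero pointwise on $F$, because $f_n\to0$ weakly.

Define
$$\varphi_n=\overline{tf_n}\,1_F,\qquad u_n=P(\rho\varphi_n).$$
Both sequences tend weakly to zero in $L^2(\Gamma)$, and $\mathcal C_+[\overline{f_n}\mu|_F]=-2\pi i\,u_n$. Since $f_n$ is bounded in $L^2(F,ds)$, equation (4.1) becomes
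$$\frac{it}{2\pi}(\beta+\mathcal C_+\sigma_n)=\overline{\varphi_n}\,u_n+\lambda_n+o(1)\quad\text{in measure on }F.\tag{4.2}$$

*Step 3: splitting into the two sides of $\Gamma$.* By (F1), write $\varphi_n=S\varphi_n+\overline{th_n}$ with $h_n$ bounded in $E^2(V)$. The operator $P\rho-\rho S$ is compact, so $u_n-\rho S\varphi_n\to0$ in $L^2(\Gamma)$. Hence
$$\overline{\varphi_n}\,u_n=\rho|S\varphi_n|^2+t\,h_nu_n+o(1)\quad\text{in }L^1(\Gamma).$$
The cross term $h_nu_n$ is analytic in $V$ and bounded in $E^1(V)$. It tends to zero at each point of $V$, since $u_n\to0$ weakly. Put
$$A_n=\frac i{2\pi}(\beta+\mathcal C\sigma_n)-h_nu_n,\qquad k_n=\rho|S\varphi_n|^2+\lambda_n\ge0.$$
The $A_n$ are bounded in $E^{3/4}(V)$ and converge pointwise in $V$ to $A=\frac i{2\pi}(\beta+\mathcal C\sigma)$. By (4.2),
$$tA_n-k_n\to0\quad\text{in measure on }F.\tag{4.3}$$
Since $[S,\sqrt\rho]$ is compact and $F$ is closed,
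$$\begin{aligned}\int_Fk_n\,ds&\le\|S(\sqrt\rho\,\varphi_n)\|^2+\int_F\lambda_n\,ds+o(1)\\&\le\|\sqrt\rho\,\varphi_n\|^2+\int_F\lambda_n\,ds+o(1)\\&=\sigma_n(F)+o(1)\le\sigma(F)+o(1).\end{aligned}\tag{4.4}$$
We may therefore assume that $k_n^{1/2}$ converges weakly in $L^2(F,ds)$ to some $y\ge0$.

*Step 4: positivity passes to the limit.* This step is a local form of the Neuwirth–Newman theorem [15] that nonnegative $H^{1/2}$ functions are constant. Put
$$B_n(\zeta)=i\zeta\chi'(\zeta)A_n(\chi(\zeta)),\qquad B(\zeta)=i\zeta\chi'(\zeta)A(\chi(\zeta)),\qquad F^*=\chi^{-1}(F).$$
The functions $(A_n\circ\chi)(\chi')^{4/3}$ are bounded in $H^{3/4}$, and $(\chi')^{-1/3}\in H^6$. By Hölder's inequality, $B_n$ is bounded in $H^{2/3}$. Also $B_n\to B$ in $\mathbb D$. On $\mathbb T$,
$$B_n=|\chi'|\,(tA_n)\circ\chi,\qquad B=|\chi'|\,J\circ\chi.$$

Let $v$ be either of the functions
$$v_1(z)=|\operatorname{Re}\sqrt{-z}|=\sqrt{(|z|-\operatorname{Re}z)/2},\qquad v_2(z)=|z|^{1/2}.$$
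Both are subharmonic on $\mathbb C$, vanish at $0$, and satisfy $|v(z)-v(z')|\le|z-z'|^{1/2}$. Thus $v(B_n)$ is majorized in $\mathbb D$ by the Poisson integral of its boundary values, and these are bounded in $L^{4/3}(\mathbb T)$.

Let $v^\infty$ be a weak limit of those boundary values. Then $v(B)$ is majorized by the Poisson integral of $v^\infty$. By Fatou's theorem,
$$v(B)\le v^\infty\quad\text{almost everywhere on }\mathbb T.$$
By (4.3) and uniform integrability,
$$v(B_n)-v(|\chi'|\,k_n\circ\chi)\to0\quad\text{in }L^1(F^*).$$

The function $v_1$ vanishes exactly on $[0,\infty)$. Hence $v_1^\infty=0$ on $F^*$, and $J\ge0$ almost everywhere on $F$.

For $v_2$ we get $v_2^\infty=|\chi'|^{1/2}\,y\circ\chi$ on $F^*$, so $J^{1/2}\le y$ on $F$. With (4.4),
$$\int_FJ\,ds\le\int_Fy^2ds\le\liminf\int_Fk_n\,ds\le\sigma(F).\tag{4.5}$$
This proves (a).

*Step 5: the case of equality.* Under the hypotheses of (b), $\lambda_n=0$ and equality holds throughout (4.5). So $y=J^{1/2}$, and all the inequalities in (4.4) are asymptotically equalities. It follows that
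$$\sqrt\rho\,|S\varphi_n|\to J^{1/2}\ \text{in }L^2(F),\qquad\|(I-S)(\sqrt\rho\,\varphi_n)\|\to0.$$
Using the compactness of $[S,\sqrt\rho]$ again, we get $\sqrt\rho\,|f_n|\to J^{1/2}$ in $L^2(F)$. This proves (b). ∎

## 5. A Smirnov theorem for Cauchy transforms

From now on $\partial K$ has finite length. Then $\Psi$ is continuous up to $\mathbb T$ and $\Psi'\in H^1(\Delta)$ [16, Chapter 10]. In particular, $\Psi'$ has finite nonzero nontangential limits almost everywhere.

The Cauchy transform need not be bounded on $L^2(\partial K)$. The next lemma replaces that missing estimate.

**Lemma 4.** *Let $\sigma$ be a finite measure on $K$, and put $H=\Psi'\cdot(\mathcal C\sigma)\circ\Psi$. If $H$ has nontangential limits almost everywhere on $\mathbb T$ and they are integrable, then $H\in H^1(\Delta)$.*

We use two results of Melnikov, Verdera and Tolsa [23, Chapters 3–4]. Let $c^2(\nu)$ be the curvature of a positive measure $\nu$, that is, the triple integral against $\nu$ of the inverse square of the circumradius. For compact $A$, let $\gamma_+(A)$ be the supremum of $\|\tau\|$ over positive measures $\tau$ on $A$ with $|\mathcal C\tau|\le1$ almost everywhere in $\mathbb C$.

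**(F4)** If $\nu\ge0$ has compact support and $|\mathcal C\nu|\le1$ almost everywhere, then $\nu(D(x,r))\le r$ for all disks, and $c^2(\nu)\le C\|\nu\|$.

**(F5)** If $\tau\ge0$ is supported on a compact set $A$, $\tau(D(x,r))\le r$ for all disks, and $c^2(\tau)\le\|\tau\|$, then $\gamma_+(A)\ge c\|\tau\|$.

The constants $c,C$ in these two statements are absolute.

**Proof of Lemma 4.** Constants may depend on $K$ and $\sigma$. They depend on the parameter $\lambda$ below only where indicated.

*Step 1: an integral estimate.* Let $\nu$ be a compactly supported probability measure with $|\mathcal C\nu|\le\Lambda$ almost everywhere. We claim that
$$\int_\Omega|\mathcal C\sigma|^{1/2}d\nu\le C\Lambda^{1/2}.\tag{5.1}$$

Apply (F4) to $\nu/\Lambda$. Then apply (F5) to $c\,\nu(A)^{1/2}\Lambda^{-1}\nu|_A$ with $c$ small. This gives
$$\gamma_+(A)\ge c'\,\nu(A)^{3/2}/\Lambda\quad\text{for every compact }A.$$
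Suppose that $A\subset\Omega$ and $\operatorname{Re}(i^k\mathcal C\sigma)>s/2$ on $A$, for some $k\in\{0,1,2,3\}$. Every $\tau$ admissible for $\gamma_+(A)$ satisfies
$$\frac s2\|\tau\|\le\Big|\int\mathcal C\sigma\,d\tau\Big|=\Big|\int\mathcal C\tau\,d\sigma\Big|\le\|\sigma\|.$$
By inner regularity, $\nu\{z\in\Omega:|\mathcal C\sigma(z)|>s\}\le C(\Lambda/s)^{2/3}$. Integrating this bound gives (5.1).

*Step 2: subdomains with Lipschitz Green functions.* Put $G=\log|\Phi|$ and $d(z)=\operatorname{dist}(z,K)$. By Koebe's theorem, $|\Phi'|\asymp G/d$ on bounded subsets of $\Omega$. For large $\lambda$ define
$$X_\lambda=\{y\in\mathbb C\setminus K:G(y)\ge\lambda d(y)\},\qquad K_\lambda=K\cup\bigcup_{y\in X_\lambda}\overline{D(y,d(y)/2)}.$$
The sets $K_\lambda$ are compact and shrink to $K$ as $\lambda\to\infty$.

Let $\Omega_\lambda$ be the unbounded component of the complement of $K_\lambda$. Let $G_\lambda\le G$ be its Green function with pole at infinity, extended by zero. It is continuous, because each point of $K_\lambda$ lies in a nondegenerate continuum in $K_\lambda$.

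Let $z\in\Omega_\lambda$ and $\delta=\operatorname{dist}(z,K_\lambda)$. We show that $G_\lambda(z)\le C\lambda\delta$. Since $z\notin X_\lambda$, we have $G(z)<\lambda d(z)$. This settles the case $\delta\ge d(z)/10$.

Otherwise a nearest point of $K_\lambda$ lies in one of the disks $\overline{D(y,r)}$, with $r=d(y)/2$. Then $|z-y|=r+\delta$ and $10\delta<d(z)\le3r+\delta$, so $\delta<r/3$. Harnack's inequality in $D(y,2r)$ gives
$$G_\lambda\le G\le CG(z)\le C\lambda r\quad\text{on }\partial D(y,3r/2).$$
The subharmonic function $G_\lambda$ vanishes on $\partial D(y,r)$. The maximum principle in the annulus gives
$$G_\lambda(z)\le C\lambda r\log(1+\delta/r)\le C\lambda\delta.$$

Since $G_\lambda$ is positive and harmonic in $D(z,\delta)$, we get $|\nabla G_\lambda(z)|\le2G_\lambda(z)/\delta\le C\lambda$. Thus $G_\lambda$ is $C\lambda$-Lipschitz on $\mathbb C$.

For $\varepsilon\ge0$, let $\nu_\varepsilon$ be the Riesz measure of $\max(G_\lambda-\varepsilon,0)$. It is a probability measure with $|\mathcal C\nu_\varepsilon|\le C\lambda$ almost everywhere, and $\nu_\varepsilon\to\nu_0$ weakly as $\varepsilon\to0$. For $\varepsilon>0$, it is harmonic measure at infinity for the domain $\{G_\lambda>\varepsilon\}$, whose closure lies in $\Omega$.

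*Step 3: two bounds.* The function
$$u=|H\circ\Phi|^{1/4}=|\mathcal C\sigma/\Phi'|^{1/4}$$
is subharmonic in $\Omega$, including at infinity. On $K_\lambda\cap\Omega$, Harnack's inequality gives $G/d\ge c\lambda$, and hence $|\Phi'|\ge c\lambda$. Since $\nu_0$ is supported on $K_\lambda$, (5.1) yields
$$\int_\Omega u^2\,d\nu_0\le C,\qquad\text{with $C$ independent of }\lambda.\tag{5.2}$$

The function $1/|\Phi'|=|\Psi'\circ\Phi|$ has a harmonic majorant in $\Omega$. So $\int|\Phi'|^{-1}d\nu_\varepsilon\le C$ for $\varepsilon>0$. By Hölder's inequality and (5.1),
$$\int u^{4/3}d\nu_\varepsilon\le\Big(\int|\mathcal C\sigma|^{1/2}d\nu_\varepsilon\Big)^{2/3}\Big(\int|\Phi'|^{-1}d\nu_\varepsilon\Big)^{1/3}\le C_\lambda.\tag{5.3}$$

*Step 4: using the boundary values.* Let $h$ be the Poisson integral in $\Delta$ of the boundary values of $|H|^{1/4}$, composed with $\Phi$. For small $\eta>0$ put
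$$A_\eta=\{z\in\Omega:G(z)<\eta,\ u(z)>h(z)+1\},$$
$$T_\eta=\{\xi\in\mathbb T:|w-\xi|<2(|w|-1)\text{ for some }w\in\Phi(A_\eta)\}.$$
Since $(u-h)\circ\Psi$ has nontangential limit zero almost everywhere, $m(T_\eta)\to0$ as $\eta\to0$.

For $w\in\Phi(A_\eta)$, the set $T_\eta$ contains an arc centered at $w/|w|$ of length comparable to $|w|-1$. So the Poisson integral of $1_{T_\eta}$ is at least $c$ on $\Phi(A_\eta)$. The mean value property gives $\nu_\varepsilon(A_\eta)\le Cm(T_\eta)$ for $\varepsilon>0$. With (5.3),
$$\int u\,d\nu_\varepsilon\le\int_{\{G\ge\eta\}}u\,d\nu_\varepsilon+h(\infty)+1+C_\lambda\,m(T_\eta)^{1/4}.$$
The function $u\,1_{\{G\ge\eta\}}$ is bounded and upper semicontinuous. Let $\varepsilon\to0$, use (5.2), and then let $\eta\to0$. We obtain
$$\limsup_{\varepsilon\to0}\int u\,d\nu_\varepsilon\le C_0,\qquad\text{with $C_0$ independent of }\lambda.$$

Fix $R>1$. For large $\lambda$ and small $\varepsilon$, the set $\{|\Phi|\ge R\}$ lies in $\{G_\lambda>\varepsilon\}$. In the latter domain $u$ has a harmonic majorant whose value at infinity is $\int u\,d\nu_\varepsilon$. Therefore
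$$\int_{\mathbb T}|H(R\xi)|^{1/4}dm(\xi)\le C_0.$$
Thus $H\in H^{1/4}(\Delta)$. By Smirnov's theorem [9, Theorem 2.11], an $H^{1/4}$ function with integrable boundary values belongs to $H^1$. ∎

## 6. Proposition 2 under hypothesis (A)

**Lemma 5.** *Up to a null set, $\mathbb T$ is a countable disjoint union of Borel sets $Y_j$ with the following property. There is a $C^1$ Jordan domain $U_j\subset\{1<|w|<\infty\}$ with $Y_j\subset\partial U_j$, such that $\Psi$ is injective on $\overline{U_j}$ and $\Psi'$ extends continuously and without zeros to $\overline{U_j}$. Moreover, no point lies in more than two of the sets $\Psi(Y_j)$.*

**Proof.** By the theorems of Lusin and Egorov, there is a compact set $Y\subset\mathbb T$, of measure arbitrarily close to $1$, such that:

- the boundary function $\Psi'$ is continuous and nonzero on $Y$;
- for each $k$, the convergence $\Psi'(w)\to\Psi'(\xi)$ in the cone $|w-\xi|\le k(|w|-1)$ is uniform in $\xi\in Y$.

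A diagonal argument gives an increasing function $e$, positive for $s>0$, with $e(0)=0$ and $e(s)=o(s)$ as $s\to0$, such that $\Psi'$ is continuous on
$$\{w:|w|\ge1+e(\operatorname{dist}(w/|w|,Y))\}.$$
Choose a $C^1$ function $\ell\ge e(\operatorname{dist}(\cdot,Y))$ on $\mathbb T$ that vanishes exactly on $Y$. For instance, on each complementary arc $\alpha<\theta<\alpha'$ take
$$\ell(e^{i\theta})=R\Big(\frac{(\theta-\alpha)(\alpha'-\theta)}{\alpha'-\alpha}\Big),$$
where $R$ is increasing and $C^1$, with $R(0)=R'(0)=0$ and $R(s/2)\ge e(s)$.

The closed region $\{|w|\ge1+\ell(w/|w|)\}$ has $C^1$ boundary, and $\Psi'$ is continuous and nonzero on it. So $\Psi$ is locally injective there. Near each $\xi\in Y$, take a small $C^1$ Jordan subdomain that shares with this region a boundary arc around $\xi$. Finitely many such arcs cover $Y$. Let $m(Y)\to1$ along a sequence and make the resulting pieces disjoint. This gives the sets $Y_j$.

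If $\xi\in Y_j$, the image under $\Psi$ of a small neighborhood of $\xi$ in $U_j$ has area density $1/2$ at $\Psi(\xi)$. For distinct points $\xi$, these images can be chosen disjoint. So at most two such points have the same image. ∎

**Proof of Proposition 2 under (A).** Put $V_j=\Psi(U_j)$ and $E_j=\Psi(Y_j)$. Then $V_j\subset\Omega$ is a $C^1$ Jordan domain, so $\sigma(V_j)=0$. In the parametrization of $E_j$ by $Y_j$,
$$ds=2\pi|\Psi'|\,dm,\qquad t=-i\xi\,\Psi'(\xi)/|\Psi'(\xi)|.$$
The sign of $t$ comes from the fact that $U_j$ lies outside the unit disk. In particular $ds|_{E_j}\ll\omega\ll\mu$, so Theorem 3 applies to $V_j$ and $E_j$.

It follows that $g$ has nontangential limits almost everywhere on $Y_j$, and that
$$J\,ds=g\,dm\tag{6.1}$$
under this parametrization. Theorem 3(a) and Lemma 5 give
$$g\ge0\ \text{almost everywhere on }\mathbb T,\qquad\int g\,dm\le\sum_j\sigma(E_j)\le2\|\sigma\|.$$

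Thus $H=g/w-\beta\Psi'$ has integrable boundary values. By Lemma 4, $H\in H^1(\Delta)$, and hence $g/w\in H^1(\Delta)$. So the Fourier coefficients of $g$ on $\mathbb T$ are its Laurent coefficients at infinity, where
$$g(w)=b\beta w+\|\sigma\|+O(1/w).$$
Since $g$ is real on $\mathbb T$, the coefficient of $w^{-k}$ is the conjugate of the coefficient of $w^k$. Therefore $g=b\beta w+\|\sigma\|+b\bar\beta w^{-1}$. ∎

**Proof of Theorem 1, part 5.** Take $\beta=0$, so that $f_n=p_n$, $\sigma=\omega$ and $g\equiv1$. Since $\partial K$ is a Jordan curve, $\Psi$ is injective on $\mathbb T$. So the $E_j$ are disjoint, and (6.1) says that $J\,ds=\omega$ on $E_j$. Also $\mu(V_j)=0$, since $Z=\emptyset$.

By Theorem 3(b), $|p_n|^2\mu\to\omega$ in total variation on every good subset of every $E_j$. Finite unions of such sets have $\omega$-measure arbitrarily close to $1$. Both $|p_n|^2\mu$ and $\omega$ are probability measures, so the convergence holds in total variation on $\mathbb C$. ∎
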